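# Convergence of standard schemes for the compressible Navier–Stokes equations to weak solutions for all γ > d/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Karper proved in 2013 that a fully discrete scheme for the three-dimensional isentropic Navier–Stokes equations converges to a weak solution when the adiabatic exponent satisfies γ > 3. We prove convergence for every γ > 3/2 in three dimensions and every γ > 1 in two. The result covers Karper's method, a MAC finite difference scheme and a collocated finite volume scheme. It holds for all finite-energy data, with no artificial pressure and no assumed bound on the numerical solutions.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be bounded and open, and let $Q=(0,T)\times\Omega$. We consider

$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\mathcal Lu,\qquad u|_{\partial\Omega}=0. \tag{1}
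$$

Here $p(\rho)=a\rho^\gamma$ and $\mathcal L=\mu\Delta+(\mu+\lambda)\nabla\operatorname{div}$, with $a,\mu>0$ and $\mu+\lambda\ge0$. Put $\nu=2\mu+\lambda$ and $H=p/(\gamma-1)$.

### Previous results

Lions [L] and Feireisl–Novotný–Petzeltová [F, FNP] developed the existence theory for $\gamma>d/2$. Recent preprints lower the three-dimensional threshold to $4/3$ on the torus [HPZ] and to $9/8$ on $\mathbb R^3$ [LZ]. These constructions take several limits in succession and do not give convergence of a numerical scheme. For schemes, the following is known.

* Karper [K] proved convergence of a finite element–finite volume method to a weak solution for $d=3$ and $\gamma>3$; see also [FKP]. To my knowledge this is still the best unconditional result of this kind.
* For smaller $\gamma$, limits have been identified as dissipative measure-valued solutions. This gives strong convergence as long as a strong solution exists [FL, FLMS, MS].
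* Feireisl, Lukáčová-Medviďová, She and Yuan [FLSY] recently proved convergence of a finite volume method to weak solutions of the Navier–Stokes–Fourier system. They assume uniform pointwise bounds on the numerical solutions.
* For the stationary problem, convergence is known for the MAC scheme when $\gamma>3$ [GHLM], and for a stabilized scheme when $\gamma>3/2$ [PS].

The condition $\gamma>3$ excludes even the monatomic gas, $\gamma=5/3$. Karper wrote that it "seems absolutely necessary to prove convergence of the method". Kwon and Novotný [KN] wrote that a convergence proof below this threshold "would be a tremendous progress".

**What is new.** Theorem 1 below replaces $\gamma>3$ by $\gamma>d/2$, the full Lions–Feireisl range, for three existing schemes. It does not treat $\gamma\le3/2$ in three dimensions.

### Method

In one step we adapt an inequality that Soga [S] introduced for a finite difference scheme for inhomogeneous *incompressible* flow. He first obtains strong convergence of the velocity from an interpolation inequality between a strong norm of the velocity and a weak norm of the momentum. He then obtains strong convergence of the density by comparing a discrete convexity inequality with the DiPerna–Lions identity for the limit. Our version of the first step (Lemma 4) allows vacuum and unbounded density. It lets us replace the numerical transport velocity by its limit.

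Strong convergence of the density meets a new obstacle. Numerical diffusion adds to the equation for a nonlinear function $b(\rho_h)$ a source that is only bounded in $L^1$. The usual pressure estimate and the usual effective viscous flux identity both pair this source with the potential $\Delta^{-1}\operatorname{div}(\rho_hu_h)$, which has no uniform $L^\infty$ bound.

We therefore truncate the potential. Truncation at a large height gives equi-integrability of the pressure (Proposition 6). Truncation of its difference from a smooth function at a small height gives the flux identity (Proposition 7). Small truncations go back to Boccardo–Murat [BM], and that step is related to the div–curl lemma of Conti–Dolzmann–Müller [CDM]. Section 7 adapts Feireisl's oscillation argument [F].

## 2. The schemes and the theorem

Throughout, $h$ runs through a sequence tending to $0$, and constants $C$ do not depend on $h$.

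### Meshes

The mesh consists either of cubes of side $h$ from a Cartesian lattice, or of conforming simplices of diameter at most $Ch$, each containing a ball of radius $h/C$. The interior $\Omega_h$ of the union of the cells lies in $\Omega$. Every compact subset of $\Omega$ lies in $\Omega_h$ for small $h$. Piecewise constant functions are extended by zero outside $\Omega_h$.

For a face $\sigma=K|L$ with unit normal $n_\sigma$ pointing from $K$ to $L$, write $[g]=g_L-g_K$ and $\{g\}=(g_K+g_L)/2$. All face fluxes $X=(X_\sigma)$ below vanish on boundary faces. Their piecewise constant divergence is defined by

$$\int\phi\operatorname{div}_hX=-\sum_\sigma|\sigma|X_\sigma[\phi]\quad\text{for all piecewise constant }\phi .$$

### Velocities

Let $\mathcal V_h$ be a finite-dimensional space with an inner product $A_h$, the discrete viscous form, and norm $\|\cdot\|_h$. Each $v\in\mathcal V_h$ determines linearly a piecewise constant vector field $\hat v$ and normal face velocities $(v_\sigma)$. We write $\operatorname{div}_hv$ for the divergence of the latter. With $e_\sigma(v)=|[\hat v]|+|v_\sigma-\{\hat v\}\cdot n_\sigma|$, we assume

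**(V1)** $\sum_\sigma h^{d-2}e_\sigma(v)^2\le C\|v\|_h^2$, where the sum includes boundary faces.

We also assume that there is a linear interpolation $\Pi_h$ into $\mathcal V_h$ with the following properties. They are required for $H^1$ fields $\psi$ supported in a fixed compact subset of $\Omega$, once $h$ is small.

**(V2)** $\|\Pi_h\psi\|_h\le C\|\nabla\psi\|_2$, and $\|\widehat{\Pi_h\psi}-\psi\|_\ell\le C_\ell h\|\nabla\psi\|_\ell$ for $2\le\ell<\infty$.

**(V3)** On each cell $K$, $\operatorname{div}_h\Pi_h\psi$ is the mean of $\operatorname{div}\psi$ over $K^*$. Here either $K^*=K$ for all cells, or the mesh is Cartesian and $K^*$ is always the concentric cube of side $2h$.

**(V4)** $\big|A_h(v,\Pi_h\psi)+\int\hat v\cdot\mathcal L\psi\big|\le Ch\|v\|_h\|\nabla^2\psi\|_2$ for $\psi\in H^2$.

Section 8 verifies (V1)–(V4) for the Crouzeix–Raviart, MAC and collocated discretizations.

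### The scheme

Let the time step $\tau$ satisfy $T/\tau\in\mathbb N$, $\tau\to0$ and $h\le C\tau$. Write $g^-$ for the value at the previous time level and $D_tg=(g-g^-)/\tau$. At each level we seek a piecewise constant $\rho_h>0$ and $u_h\in\mathcal V_h$ such that, with $m_h=\rho_h\hat u_h$ and $p_h=p(\rho_h)$,

$$D_t\rho_h+\operatorname{div}_hF=0,\tag{2}$$

$$\int(D_tm_h+\operatorname{div}_hG)\cdot\hat v+A_h(u_h,v)-\int p_h\operatorname{div}_hv=0\qquad\forall v\in\mathcal V_h.\tag{3}$$

On interior faces, with $u_\sigma=(u_h)_\sigma$,

$$F_\sigma=\{\rho_h\}u_\sigma-\kappa_\sigma[\rho_h],\qquad G_\sigma=F_\sigma\{\hat u_h\}-\beta_\sigma[\hat u_h].$$

The coefficient $\kappa_\sigma$ is a continuous function of $u_\sigma$, and $\beta_\sigma$ is a continuous function of $(\rho_K,\rho_L,u_\sigma)$. We assume

$$\max\{|u_\sigma|/2,\ \varepsilon_h\}\le\kappa_\sigma\le C(1+|u_\sigma|),\qquad \varepsilon_h/h\to\infty,\qquad 0\le\beta_\sigma\le C\kappa_\sigma\{\rho_h\}.\tag{4}$$

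The usual diffusive upwind flux $\kappa_\sigma=|u_\sigma|/2+h^\alpha$ satisfies (4) for $0\le\alpha<1$. The momentum flux of [K, HS] has $\beta_\sigma=\rho^{\rm up}|u_\sigma|/2$, where $\rho^{\rm up}$ is the upwind density. The flux $G_\sigma=\{m_h\}u_\sigma-\kappa_\sigma[m_h]$ of [FLMS] has $\beta_\sigma=\kappa_\sigma\{\rho_h\}-u_\sigma[\rho_h]/4$. Both satisfy (4).

### Data and weak solutions

Let $\rho_0\ge0$, let $m_0=0$ where $\rho_0=0$, and suppose

$$E_0=\int\Big(\frac{|m_0|^2}{2\rho_0}+H(\rho_0)\Big)<\infty .$$

The discrete energy is $E_h=\int(\frac12\rho_h|\hat u_h|^2+H(\rho_h))$. We take piecewise constant data $\rho_h^0>0$ and $m_h^0=\rho_h^0\hat u_h^0$ on $\Omega_h$ that converge to $\rho_0,m_0$ in $L^1$ and satisfy $\limsup E_h^0\le E_0$. By Jensen's inequality, the cell means of $\rho_0+h$ and $m_0$ qualify.

A *finite-energy renormalized weak solution* is a pair $0\le\rho\in L^\infty(0,T;L^\gamma)$, $u\in L^2(0,T;H_0^1)$, extended by zero, with the following three properties.

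(i) The identity

$$\iint\Big(\Phi(\rho)(\partial_t\varphi+u\cdot\nabla\varphi)-(\rho\Phi'(\rho)-\Phi(\rho))\varphi\operatorname{div}u\Big)+\int\Phi(\rho_0)\varphi(0)=0\tag{5}$$

holds for all $\varphi\in C_c^\infty([0,T]\times\mathbb R^d)$ with $\varphi(T)=0$. Here $\Phi$ is the identity, or any function in $C^1[0,\infty)$ with $\Phi(0)=0$ and $\Phi'$ compactly supported.

(ii) The momentum equation, with initial value $m_0$, holds against test fields in $C_c^\infty([0,T)\times\Omega)$.

(iii) With $A(u,v)=\int(\mu\nabla u:\nabla v+(\mu+\lambda)\operatorname{div}u\operatorname{div}v)$, for a.e. $t$,

$$\int\big(\tfrac12\rho|u|^2+H(\rho)\big)(t)+\int_0^tA(u,u)\le E_0 .$$

We extend discrete functions in time by their level-$n$ value on $((n-1)\tau,n\tau]$.

> **Theorem 1.** Let $\gamma>d/2$. Under the assumptions above, the scheme (2)–(3) has a solution. Every sequence of solutions has a subsequence such that
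>
> * $\rho_h\to\rho$ a.e. in $Q$, and in $L^\gamma((0,T)\times\Omega')$ for every compact $\Omega'\subset\Omega$;
> * $\hat u_h\rightharpoonup u$ weakly in $L^2(Q)$;
> * $\sqrt{\rho_h}\,\hat u_h\to\sqrt\rho\,u$ strongly in $L^2(Q)$,
>
> where $(\rho,u)$ is a finite-energy renormalized weak solution of (1) with data $(\rho_0,m_0)$.

## 3. Stability and consistency

### Exponents and notation

Write $L^\ell L^{\ell_1}$ for $L^\ell(0,T;L^{\ell_1}(\Omega))$. A prime on an exponent denotes its conjugate. Since $\gamma>d/2$, we can fix $s\in(2,\infty)$ with

$$\vartheta:=1-\frac d2+\frac ds>0,\qquad\frac1\gamma+\frac2s<1 .$$

Put $q_0=2\gamma/(\gamma+1)$ and choose $q,r$ with

$$\max\Big\{\frac1{q_0},\frac1\gamma+\frac1s\Big\}<\frac1q<1-\frac1s,\qquad\frac1r=\frac1q+\frac1s .$$

Then $1<r<q<q_0<2<q'<s$ and $q<\gamma$. The embedding $L^q(\Omega)\subset H^{-1}(\Omega)$ is compact.

Let $\tilde g$ be the continuous piecewise linear interpolant of $g$ in time. Thus $\partial_t\tilde g=D_tg$ and $|\tilde g-g|\le|g-g^-|$. On a cell $K$, define

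* $\delta g$ as the largest $|[g]|$ over the interior faces of $K$;
* $e_h$ as the largest $e_\sigma(u_h)$ over all faces of $K$;
* $\rho_h^+$ as the largest value of $\rho_h$ on $K$ and its face neighbours.

Finally put $U_h=1+|\hat u_h|+e_h$ and $\theta_h=\operatorname{div}_hu_h$. On the faces of $K$ we have $|u_\sigma-\hat u_K\cdot n_\sigma|\le e_h$, and hence $|u_\sigma|+\kappa_\sigma\le CU_h$.

### Two reconstructions

Let $\mathcal IX$ be the lowest-order Raviart–Thomas field with normal components $X_\sigma$, extended by zero. Then $\operatorname{div}\mathcal IX=\operatorname{div}_hX$ on $\mathbb R^d$. Since constant vectors $c$ are reproduced on each cell,

$$|\mathcal IX-c|+h|\operatorname{div}_hX|\le C\max_{\sigma\subset\partial K}|X_\sigma-c\cdot n_\sigma|\quad\text{on }K.\tag{6}$$

Taking $X_\sigma=u_\sigma$ and using (V1) gives, for $g\in H^1(\mathbb R^d)$,

$$\|\theta_h\|_2\le C\|u_h\|_h,\qquad\Big|\int(\theta_hg+\hat u_h\cdot\nabla g)\Big|\le Ch\|u_h\|_h\|\nabla g\|_2.\tag{7}$$

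Let $u_h^\sharp\in H_0^1(\Omega)$ be continuous and piecewise linear (multilinear on cubes). Its value at an interior vertex is the average of the adjacent values of $\hat u_h$, and its value at a boundary vertex is zero. A vertex value differs from each adjacent cell value by at most the sum of the face jumps around that vertex. So (V1) and the inverse inequality give

$$\|\nabla u_h^\sharp\|_2\le C\|u_h\|_h,\qquad\|u_h^\sharp-\hat u_h\|_s+\|e_h\|_s\le Ch^\vartheta\|u_h\|_h.\tag{8}$$

### Renormalization and energy

For $B\in C^2(0,\infty)$, put

$$B(y|z)=B(y)-B(z)-B'(z)(y-z),\qquad F^B_\sigma=\{B(\rho_h)\}u_\sigma-\kappa_\sigma[B(\rho_h)],\qquad J_B=\mathcal IF^B.$$

Let $u_{KL}$ be the face velocity out of $K$, and set $c_{KL}=\kappa_\sigma-u_{KL}/2\ge0$. The mass flux out of $K$ is $\rho_Ku_{KL}-c_{KL}(\rho_L-\rho_K)$. Multiplying (2) by $B'(\rho_K)$ therefore gives

$$D_tB(\rho_h)+\operatorname{div}J_B+S_B=0,\qquad S_B=(\rho_hB'(\rho_h)-B(\rho_h))\theta_h+N_B,\tag{9}$$

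where

$$N_B|_K=\frac{B(\rho_K^-|\rho_K)}\tau+\sum_{\sigma=K|L}\frac{|\sigma|}{|K|}c_{KL}B(\rho_L|\rho_K)$$

and the sum is over interior faces. The term $N_B$ is linear in $B$ and nonnegative for convex $B$. If $B(0)=0$, then (9) holds on all of $\mathbb R^d$.

Test (3) with $u_h$ and (2) with $-|\hat u_h|^2/2$, and add the integral of (9) for $B=H$. Since $\rho H'-H=p$, we obtain

$$D_tE_h+\|u_h\|_h^2+\int N_H+\frac1{2\tau}\int\rho_h^-|\hat u_h-\hat u_h^-|^2+\sum_{\sigma\text{ interior}}|\sigma|\beta_\sigma|[\hat u_h]|^2=0.\tag{10}$$

**Solvability.** For given $u_h$, equation (2) is a linear system for $\rho_h$. After multiplication by $|K|$, its matrix has nonpositive off-diagonal entries and positive column sums. It is a nonsingular M-matrix, so there is a unique positive solution, and it depends continuously on $u_h$.

Insert this solution into (3). By the computation giving (10), the residual tested with $u_h$ is at least $\|u_h\|_h^2-E_h^-/\tau$. This is positive on a large sphere, so Brouwer's theorem gives a solution.

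**Uniform bounds.** By (7), (8), (10) and Hölder's inequality,

$$\sup_tE_h+\|m_h\|_{L^\infty L^{q_0}}+\int_0^T\|u_h\|_h^2+\|\theta_h\|_{L^2(Q)}+\|U_h\|_{L^2L^s}+\|N_H\|_{L^1(Q)}\le C.\tag{11}$$

Moreover $e_h\to0$ in $L^2L^s$, and hence $\rho_h^+e_h\to0$ in $L^2L^q$.

**Lemma 2.** The functions $\delta g$ and $g-g^-$ tend to zero in $L^1(Q)$ for $g=p_h$, in $L^2L^\gamma$ for $g=\rho_h$, and in $L^2L^q$ for $g=m_h$.

*Proof.* We have $H(y|z)\ge c(y^{\gamma/2}-z^{\gamma/2})^2$. Indeed, the quotient is homogeneous of degree zero and extends to a positive continuous function on the closed segment $y+z=1$, $y,z\ge0$.

Since $c_{KL}+c_{LK}\ge2\varepsilon_h$, the bound on $N_H$ gives, for $z_h=\rho_h^{\gamma/2}$,

$$\|z_h-z_h^-\|_{L^2(Q)}^2\le C\tau,\qquad\|\delta z_h\|_{L^2(Q)}^2\le Ch/\varepsilon_h\to0 .$$

Cauchy–Schwarz gives the claim for $p_h=az_h^2$. The claim for $\rho_h$ follows from $|y-z|^\gamma\le|y^\gamma-z^\gamma|$ and the $L^\infty L^\gamma$ bound.

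For the momentum,

$$\delta m_h\le|\hat u_h|\,\delta\rho_h+\rho_h^+e_h,\qquad m_h-m_h^-=(\rho_h-\rho_h^-)\hat u_h+\rho_h^-(\hat u_h-\hat u_h^-).$$

Both tend to zero in $L^1(Q)$, where the last term is handled by $\iint\rho_h^-|\hat u_h-\hat u_h^-|^2\le C\tau$. Both are bounded in $L^\infty L^{q_0}$, so interpolation finishes the proof. ∎

Call $b\in C^2[0,\infty)$ *admissible* if $b(0)=0$, $b'$ has compact support and $b''=0$ near $0$. Write $b_h=b(\rho_h)$. If $|b''|\le c_bH''$, then $c_bH\pm b$ are convex, so

$$\|N_b\|_{L^1(Q)}\le C\sup(|b''|/H'').\tag{12}$$

In particular, $S_b$ is bounded in $L^1(Q)$. By Lemma 2, $\delta b_h$ and $b_h-b_h^-$ tend to zero in every $L^\ell(Q)$ with $\ell<\infty$.

Put $p_h^*=\sum_Kp_K\,|K|\,|K^*|^{-1}\mathbf 1_{K^*}$. It is bounded in $L^\infty L^1$. Either $p_h^*=p_h$, or, away from the boundary, $p_h^*$ is the average of $p_h$ over the $2^d$ cells around the nearest vertex. By Lemma 2, $p_h^*-p_h\to0$ in $L^1((0,T)\times\Omega')$ for every compact $\Omega'\subset\Omega$.

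**Lemma 3.** We have $J_{\rm id}-m_h\to0$ in $L^1(Q)$, and $J_b-b_h\hat u_h\to0$ in $L^1L^{q'}$ for admissible $b$. For each compact $\Omega'\subset\Omega$ there are functions $\xi_h\to0$ in $L^1(0,T)$ such that

$$\Big|\int\big(D_tm_h\cdot\psi-m_h\otimes\hat u_h:\nabla\psi-p_h^*\operatorname{div}\psi\big)+A_h(u_h,\Pi_h\psi)\Big|\le\xi_h(t)\|\nabla\psi\|_{r'}\tag{13}$$

for all $\psi\in W^{1,r'}$ supported in $\Omega'$.

*Proof.* By (6),

$$|J_B-B(\rho_h)\hat u_h|\le C\big(U_h\,\delta B(\rho_h)+|B(\rho_h)|e_h\big).$$

Boundary faces are covered because $|\hat u_h|\le e_h$ on cells that have one. Since $q'<s$, the first two claims follow from Hölder's inequality.

Next use the identities

$$\{\rho_h\}\{\hat u_h\}=\{m_h\}-\tfrac14[\rho_h][\hat u_h],\qquad[\rho_h]\{\hat u_h\}=[m_h]-\{\rho_h\}[\hat u_h].$$

With (4), they give on every face of $K$

$$|G_\sigma-m_K(\hat u_K\cdot n_\sigma)|\le C(\delta m_h+\rho_h^+e_h)U_h .$$

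The right side tends to zero in $L^1L^r$. By (6), so do $\mathcal IG-m_h\otimes\hat u_h$ and $h\operatorname{div}_hG$.

Put $X_h=D_tm_h+\operatorname{div}_hG$. Since $h\le C\tau$, Lemma 2 now gives $hX_h\to0$ in $L^1L^r$. Take $v=\Pi_h\psi$ in (3). By (V2), replacing $\hat v$ by $\psi$ costs at most $C\|hX_h\|_r\|\nabla\psi\|_{r'}$. Finally, $\int\operatorname{div}_hG\cdot\psi=-\int\mathcal IG:\nabla\psi$, and (V3) gives $\int p_h\operatorname{div}_h\Pi_h\psi=\int p_h^*\operatorname{div}\psi$. ∎

## 4. Strong convergence of the velocity

Fix a smooth, concave, nondecreasing function $T_1$ with $T_1(z)=z$ on $[0,1]$ and $T_1=2$ on $[3,\infty)$. The functions $T_k(z)=kT_1(z/k)$, $k\in\mathbb N$, are admissible.

We pass to subsequences without relabelling, and an overline denotes a weak limit. We may assume that $u_h^\sharp\rightharpoonup u$ in $L^2(0,T;H_0^1)$. By (7) and (8), $\hat u_h\rightharpoonup u$ in $L^2L^s$ and $\theta_h\rightharpoonup\operatorname{div}u$ in $L^2(Q)$.

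Let $g_h$ be one of $\rho_h$, $m_h$, $T_k(\rho_h)$. By (9), (12) and Lemma 3, the function $t\mapsto\int g_h\phi$ has uniformly bounded variation for each $\phi\in C_c^\infty(\Omega)$. Helly's theorem and a diagonal argument give

$$\rho_h(t)\rightharpoonup\rho(t),\quad m_h(t)\rightharpoonup m(t),\quad T_k(\rho_h)(t)\rightharpoonup\overline{T_k}(t)\quad\text{in }L^q(\Omega)\text{ for a.e. }t.\tag{14}$$

By dominated convergence, $\rho_h\to\rho$ in $L^2(0,T;H^{-1})$. Pairing with $u_h^\sharp$ and using (8) shows that $m=\rho u$.

**Lemma 4.** We have $\iint\rho_h|\hat u_h-u|^2\to0$. Consequently, for admissible $b$,

$$m_h\otimes(\hat u_h-u)\to0\ \text{ in }L^1L^r,\qquad J_b-b_hu\to0\ \text{ in }L^1L^{q'}.\tag{15}$$

*Proof.* Pair $m_h-\rho_hu$ with $\hat u_h-u=(u_h^\sharp-u)+(\hat u_h-u_h^\sharp)$. By (8) we obtain the interpolation inequality

$$\int\rho_h|\hat u_h-u|^2\le C\big(\|u_h\|_h+\|\nabla u\|_2\big)\big(\|m_h-\rho_hu\|_{H^{-1}}+h^\vartheta\|m_h-\rho_hu\|_q\big).$$

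For a.e. $t$, the function $m_h-\rho_hu$ tends weakly to zero in $L^q$, and its norm is at most $C(1+\|u(t)\|_s)$. Hence the last factor tends to zero in $L^2(0,T)$. This proves the first claim.

It follows that $m_h\otimes(\hat u_h-u)\to0$ in $L^1(Q)$. This sequence is bounded in $L^2L^{r_0}$, where $1/r_0=1/q_0+1/s<1/r$. Likewise $b_h^2\le C\rho_h$, so $b_h(\hat u_h-u)$ tends to zero in $L^2(Q)$, and it is bounded in $L^2L^s$. Interpolation and Lemma 3 give (15). ∎

From now on we use (13) with $m_h\otimes u$ in place of $m_h\otimes\hat u_h$.

## 5. Equi-integrability of the pressure

Let $\mathcal K=\nabla\Delta^{-1}$ on $\mathbb R^d$, which is convolution with $c_dx/|x|^d$. Its components are antisymmetric operators. The operators $\mathcal R_{ij}=\partial_i\mathcal K_j$ are symmetric and bounded on $L^\ell$ for $1<\ell<\infty$. Repeated indices are summed.

Fix a ball $O\supset\overline\Omega$ and $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$. Define

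$$w_h=\mathcal K_i(\chi\tilde m_{h,i}),\qquad w=\mathcal K_i(\chi m_i),\qquad\mathcal D=\partial_t+u\cdot\nabla .$$

The functions $w_h(t)$ are bounded in $W^{1,q}(O)$, uniformly for $t\in[0,T]$. By (14), Lemma 2 and Rellich's theorem, $w_h\to w$ in $L^1(Q)$.

Define $V_h(t)\in L^2(\Omega)$ by

$$\int V_hg=A_h\big(u_h,\Pi_h(\chi\mathcal Kg)\big)\qquad\forall g\in L^2(\Omega),$$

and put $Y_h=\mathcal K_i(p_h^*\partial_i\chi)$. By (V2), $V_h$ is bounded in $L^2(Q)$. By Young's inequality, $Y_h$ is bounded in $L^\infty L^\ell$ for $\ell<d/(d-1)$.

**Lemma 5.** There is a sequence $Z_h$, strongly convergent in $L^1(Q)$, such that

$$\mathcal Dw_h+\chi p_h=V_h+Y_h+Z_h\quad\text{in }Q.\tag{16}$$

*Proof.* Take $\psi=\chi\mathcal Kg$ in (13), with $g\in L^{r'}(\Omega)$ arbitrary, and move all operators off $g$. By duality,

$$\partial_tw_h+\mathcal R_{ij}(\chi m_{h,i}u_j)-\mathcal K_i(m_{h,i}\,u\cdot\nabla\chi)+\chi p_h^*-Y_h-V_h\to0\quad\text{in }L^1L^r.$$

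Both $\chi(p_h^*-p_h)$ and $u\cdot\nabla w_h-u_j\mathcal R_{ij}(\chi m_{h,i})$ tend to zero in $L^1(Q)$. So (16) holds with $Z_h=\mathcal C_um_h+o(1)$ in $L^1(Q)$, where

$$\mathcal C_vf=v_j\mathcal R_{ij}(\chi f_i)-\mathcal R_{ij}(v_j\chi f_i)+\mathcal K_i(f_i\,v\cdot\nabla\chi).$$

The operator $\mathcal C_v:L^q(\Omega)\to L^r(\Omega)$ has norm at most $C\|v\|_s$. For $v\in C_c^\infty$, its kernel is $O(|x-y|^{1-d})$, so it is compact. By density it is compact for every $v\in L^s$. Now (14) and dominated convergence give $\mathcal C_um_h\to\mathcal C_um$ in $L^1L^r$. ∎

The next inequality is how we control the source $S_b$. Let $\Theta_M(z)=\max\{-M,\min\{z,M\}\}$. Let $b$ be admissible, $\varphi$ smooth, and $z\in W^{1,1}((0,T)\times O)$. Multiplying (9) by $\varphi\Theta_M(z)$ and integrating by parts gives

$$
\begin{aligned}
&\Big|\iint_{\{|z|<M\}}\varphi\,(\tilde b_h\partial_tz+J_b\cdot\nabla z)\Big|\\
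&\qquad\le M\Big(\|\varphi\|_\infty\big(2\sup_t\|\tilde b_h\|_1+\|S_b\|_{L^1(Q)}\big)+\|\tilde b_h\partial_t\varphi+J_b\cdot\nabla\varphi\|_{L^1(Q)}\Big).
\end{aligned}\tag{17}
$$

The integration by parts is legitimate because, for fixed $h$, all fields in (9) are bounded and vanish outside $\overline{\Omega_h}$.

**Proposition 6.** The sequences $\chi p_h$ and $\partial_tw_h$ are equi-integrable in $Q$.

*Proof.* The sequence $|u||\nabla w_h|$ is bounded in $L^2L^r$. By (16),

$$f_h:=\partial_tw_h+\chi p_h$$

is therefore equi-integrable. It suffices to show that

$$\lim_{k\to\infty}\limsup_{h\to0}\iint_{\{\rho_h>2k\}}\chi p_h=0.\tag{18}$$

*Step 1: the set where $w_h$ is large.* Since $\mathbf 1_{\{|w_h|\ge M\}}\partial_tw_h=\partial_t(w_h-\Theta_M(w_h))$,

$$\iint_{\{|w_h|\ge M\}}\chi p_h\le\iint_{\{|w_h|\ge M\}}|f_h|+2\sup_t\int_\Omega(|w_h|-M)_+ .$$

The right side tends to zero as $M\to\infty$, uniformly in $h$, because $w_h(t)$ is uniformly bounded in $L^q$.

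*Step 2: the set where $w_h$ is bounded.* Take $b(z)=\zeta(z/k)$, where $\zeta$ is smooth and nondecreasing, $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. At every time level, $|\{\rho_h>k\}|\le Ck^{-\gamma}$. Also $|zb'-b|\le C\mathbf 1_{\{z>k\}}$ and $|b''|\le Ck^{-\gamma}H''$. By (11) and (12),

$$\sup_t\|\tilde b_h\|_1+\|S_b\|_{L^1(Q)}\le Ck^{-\gamma/2}.$$

Multiply $\chi p_h=f_h-\partial_tw_h$ by $\tilde b_h\mathbf 1_{\{|w_h|<M\}}$, and use (17) with $\varphi=1$ and $z=w_h$:

$$\iint_{\{|w_h|<M\}}\chi p_h\tilde b_h\le CMk^{-\gamma/2}+\iint\big(\tilde b_h|f_h|+|J_b||\nabla w_h|\big).$$

Let $h\to0$ with $k$ fixed. By (15), we may replace $J_b$ by $b_hu$.

We may also replace $\tilde b_h$ by $b_h$ on the left. Indeed, $b_h\ne b_h^-$ implies $\min\{\rho_h,\rho_h^-\}\le2k$, so

$$p_h|\tilde b_h-b_h|\le p(2k)|b_h-b_h^-|+|p_h-p_h^-|\to0\quad\text{in }L^1(Q).$$

Hence

$$\limsup_{h\to0}\iint_{\{|w_h|<M,\ \rho_h>2k\}}\chi p_h\le CMk^{-\gamma/2}+\sup_h\iint\big(\tilde b_h|f_h|+b_h|u||\nabla w_h|\big).$$

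The functions $b_h$ and $\tilde b_h$ take values in $[0,1]$ and vanish outside sets of measure $Ck^{-\gamma}$. By equi-integrability, the right side tends to zero as $k\to\infty$. Letting $M\to\infty$ and using Step 1 proves (18). ∎

Since $\chi$ is arbitrary, we may assume that $p_h\rightharpoonup\overline p$ in $L^1((0,T)\times\Omega')$ for every compact $\Omega'\subset\Omega$.

## 6. The effective viscous flux

Let $\omega_\eta$ denote a standard mollifier in $x$ at scale $\eta$.

**Proposition 7.** For every $k$ and every $\varphi\in C_c^\infty(Q)$,

$$\iint\varphi\,\big(T_k(\rho_h)-\overline{T_k}\big)(p_h-\nu\theta_h)\to0 .$$

*Proof.* Put $b=T_k$, $g_h=\varphi(b_h-\overline{T_k})$ and $\Sigma=\operatorname{supp}\varphi$. Choose $\chi=1$ near the spatial projection of $\Sigma$.

The sequence $g_h$ is uniformly bounded, and $g_h(t)\rightharpoonup0$ for a.e. $t$. Thus $\iint g_hZ_h\to0$. The kernel of $\mathcal K$ is smooth away from the origin, and $\operatorname{supp}\nabla\chi$ is separated from the support of $g_h$. Therefore

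$$\mathcal Kg_h\to0\quad\text{in }L^2(0,T;C^1(\operatorname{supp}\nabla\chi)).\tag{19}$$

It follows that $\iint g_hY_h=-\iint p_h^*\nabla\chi\cdot\mathcal Kg_h\to0$. By (16), it remains to prove

$$\text{(a)}\ \iint g_h\,\mathcal Dw_h\to0,\qquad\qquad\text{(b)}\ \iint g_h(V_h-\nu\theta_h)\to0 .$$

*Proof of (a).* By Proposition 6, $\partial_tw\in L^1(Q)$ and $\mathcal Dw_h\rightharpoonup\mathcal Dw$ in $L^1(Q)$.

By mollification, choose smooth functions $w^j$ such that, near $\Sigma$, $w^j\to w$ and $\partial_tw^j\to\partial_tw$ in $L^1$, and $\nabla w^j\to\nabla w$ in $L^2_tL^q_x$. Then $\mathcal Dw^j\to\mathcal Dw$ in $L^1(\Sigma)$. With $z_{h,j}=w_h-w^j$, the whole family $\{\mathcal Dz_{h,j}\}_{h,j}$ is equi-integrable on $\Sigma$.

Apply (17) to $z_{h,j}$ with a small height $M=\eta$. The right side is at most $C\eta$, with $C$ independent of $h$, $j$ and $\eta$. For fixed $j$, the following two terms tend to zero in $L^1(\Sigma)$:

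* $(\tilde b_h-b_h)\partial_tz_{h,j}$, because the first factor is bounded and tends to zero in measure, and the second is equi-integrable;
* $(J_b-b_hu)\cdot\nabla z_{h,j}$, by (15) and the $L^\infty L^q$ bound on $\nabla z_{h,j}$.

Consequently

$$\limsup_{h\to0}\Big|\iint\varphi b_h\mathcal Dz_{h,j}\Big|\le C\eta+C\limsup_{h\to0}\iint_{\Sigma\cap\{|z_{h,j}|\ge\eta\}}|\mathcal Dz_{h,j}| .$$

The upper limit of the measure of the last set is at most $\|w-w^j\|_{L^1(\Sigma)}/\eta$. By equi-integrability, the last term tends to zero as $j\to\infty$. Since $\eta$ is arbitrary, so does the left side.

On the other hand,

$$\lim_{j\to\infty}\lim_{h\to0}\iint\varphi b_h\mathcal Dw^j=\iint\varphi\overline{T_k}\,\mathcal Dw .$$

Hence $\iint\varphi b_h\mathcal Dw_h\to\iint\varphi\overline{T_k}\,\mathcal Dw$. The integral $\iint\varphi\overline{T_k}\,\mathcal Dw_h$ has the same limit. This proves (a).

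*Proof of (b).* As in [K], we use the absence of density oscillations at the grid scale. Fix $\Lambda\ge1$ and put $g_h^\Lambda=g_h*\omega_{\Lambda h}$.

In a compact subset of $\Omega$, cells at distance at most $\Lambda h$ are joined by a chain of at most $C_\Lambda$ face neighbours. Since $\delta b_h\to0$ in $L^2(Q)$, and since $\varphi$ and $\overline{T_k}$ are fixed,

$$g_h^\Lambda-g_h\to0\quad\text{in }L^2(Q).$$

The field $\psi=\chi\mathcal Kg_h^\Lambda$ satisfies

$$h\|\nabla^2\psi\|_2+h\|\nabla g_h^\Lambda\|_2\le C(h+\Lambda^{-1}),$$

with $C$ independent of $\Lambda$. Since $\mathcal L\mathcal Kg=\nu\nabla g$, for small $h$ we have

$$\mathcal L\psi=\nu\nabla g_h^\Lambda+(\mathcal L\chi-\chi\mathcal L)\mathcal Kg_h^\Lambda .$$

The commutator in the last term is a first-order operator with coefficients supported in $\operatorname{supp}\nabla\chi$. That term tends to zero in $L^2(Q)$, because (19) also holds for $g_h^\Lambda$. By (V4) and (7),

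$$\iint V_hg_h^\Lambda=-\nu\iint\hat u_h\cdot\nabla g_h^\Lambda+O(\Lambda^{-1})+o(1)=\nu\iint\theta_hg_h^\Lambda+O(\Lambda^{-1})+o(1).$$

Since $V_h$ and $\theta_h$ are bounded in $L^2(Q)$, it follows that $\limsup_h|\iint g_h(V_h-\nu\theta_h)|\le C/\Lambda$. Let $\Lambda\to\infty$. ∎

## 7. Proof of Theorem 1

Let $\overline{T_k\theta}$ and $R_k$ be the weak $L^2(Q)$ limits of $T_k(\rho_h)\theta_h$ and $(\rho_hT_k'(\rho_h)-T_k(\rho_h))\theta_h$. We may assume that $\rho_h$ generates a Young measure. Its barycentre is $\rho$.

### Step 1: a bound on oscillations

Convexity of $p$ and concavity of $T_k$ give $(\overline p-p(\rho))(\overline{T_k}-T_k(\rho))\le0$. Also

$$a|T_k(y)-T_k(z)|^{\gamma+1}\le(p(y)-p(z))(T_k(y)-T_k(z)).$$

For $0\le\varphi\in C_c^\infty(Q)$, Proposition 7 therefore yields

$$a\limsup_h\iint\varphi|T_k(\rho_h)-T_k(\rho)|^{\gamma+1}\le\lim_h\iint\varphi\,p_h\big(T_k(\rho_h)-\overline{T_k}\big)=\nu\iint\varphi\big(\overline{T_k\theta}-\overline{T_k}\operatorname{div}u\big).$$

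In particular,

$$\overline{T_k\theta}\ge\overline{T_k}\operatorname{div}u\quad\text{a.e.}\tag{20}$$

Since $T_k$ is bounded, we may let $\varphi\uparrow1$. The right side becomes

$$\nu\lim_h\iint(\theta_h-\operatorname{div}u)(T_k(\rho_h)-T_k(\rho))\le C\limsup_h\|T_k(\rho_h)-T_k(\rho)\|_{L^2(Q)} .$$

As $\gamma+1>2$, this bounds the first term below, and weak lower semicontinuity bounds the second:

$$\limsup_h\|T_k(\rho_h)-T_k(\rho)\|_{L^{\gamma+1}(Q)}+\|\overline{T_k}-T_k(\rho)\|_{L^{\gamma+1}(Q)}\le C,\tag{21}$$

with $C$ independent of $k$. Both $\overline{T_k}$ and $T_k(\rho)$ are within $Ck^{1-\gamma}$ of $\rho$ in $L^1(Q)$. By interpolation,

$$\overline{T_k}-T_k(\rho)\to0\quad\text{in }L^2(Q)\text{ as }k\to\infty.\tag{22}$$

### Step 2: the limit is renormalized

Identity (5) for $\Phi=\mathrm{id}$ follows from (2) and Lemma 3. Now let $\Phi(0)=0$ and $\operatorname{supp}\Phi'\subset[0,M]$. Denote the left side of (5) by $\mathcal E(\rho,\rho_0)$.

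Take (9) with $B=b=T_k$ and convolve it with $\omega_\eta$. Multiply by $\varphi\,\Phi'(\tilde b_h*\omega_\eta)$ and integrate, using the chain rule and integration by parts in $t$. By (12), the term containing $N_b$ is at most $Ck^{1-\gamma}$ in absolute value, uniformly in $h$ and $\eta$.

All other terms converge as $h\to0$. Indeed, $\tilde b_h*\omega_\eta\to f_\eta:=\overline{T_k}*\omega_\eta$ boundedly and in measure by (14), and $J_b\rightharpoonup\overline{T_k}u$ in $L^1$ by (15).

Next let $\eta\to0$. Since $\overline{T_k}\in L^\infty$ and $u\in L^2(0,T;H^1(\mathbb R^d))$, the commutator lemma [DL, Lemma II.1] gives

$$\operatorname{div}(\overline{T_k}u)*\omega_\eta-\operatorname{div}(f_\eta u)\to0\quad\text{in }L^1 .$$

Using $\Phi'(f)\operatorname{div}(fu)=\operatorname{div}(\Phi(f)u)+(f\Phi'(f)-\Phi(f))\operatorname{div}u$ for $f=f_\eta$, we obtain

$$\big|\mathcal E(\overline{T_k},T_k(\rho_0))\big|\le Ck^{1-\gamma}+C\|R_k\|_{L^1(Q_k)},\qquad Q_k=Q\cap\{\overline{T_k}\le M\}.$$

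Since $|zT_k'-T_k|\le T_k\mathbf 1_{\{z>k\}}$,

$$\|R_k\|_{L^1(Q_k)}\le C\limsup_h\|T_k(\rho_h)\mathbf 1_{\{\rho_h>k\}}\|_{L^2(Q_k)} .$$

The function on the right has $L^1$ norm at most $Ck^{1-\gamma}$. By (21) and the definition of $Q_k$, the upper limit of its $L^{\gamma+1}(Q_k)$ norm is bounded independently of $k$. Interpolation gives $\|R_k\|_{L^1(Q_k)}\to0$. Letting $k\to\infty$ proves (5).

### Step 3: strong convergence of the density

Put

$$\Phi_k(z)=-z\int_z^\infty T_k(y)y^{-2}\,dy,\qquad\Phi_k(0)=0 .$$

This function is continuous, and it is constant for $z\ge3k$. It satisfies $z\Phi_k'-\Phi_k=T_k$ and $\Phi_k''=T_k'/z\ge0$.

Identity (5) holds for $\Phi_k$. To see this, apply it to $\Phi=\Phi_k(\cdot+\epsilon)-\Phi_k(\epsilon)$; both $\Phi$ and $z\Phi'-\Phi$ converge uniformly as $\epsilon\to0$. Taking $\varphi=T-t$ on $\overline\Omega$ gives

$$\iint\Phi_k(\rho)+\iint(T-t)T_k(\rho)\operatorname{div}u=T\int\Phi_k(\rho_0).$$

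Now integrate (9) for $B=\Phi_k$ against $T-t$, drop $N_{\Phi_k}\ge0$, and let $h\to0$:

$$\iint\overline{\Phi_k}+\iint(T-t)\overline{T_k\theta}\le T\int\Phi_k(\rho_0).$$

Subtracting and using (20) and (22),

$$0\le I_k:=\iint\big(\overline{\Phi_k}-\Phi_k(\rho)\big)\le T\|T_k(\rho)-\overline{T_k}\|_{L^2(Q)}\|\operatorname{div}u\|_{L^2(Q)}\to0\quad(k\to\infty).$$

The sequence $I_k$ is nondecreasing, because $\Phi_{k+1}-\Phi_k$ is convex. Hence $I_k=0$ for all $k$.

Thus, at almost every point, the Young measure gives equality in Jensen's inequality for every $\Phi_k$. Since $\Phi_k$ is strictly convex on $[0,k]$, that measure is a Dirac mass. So $\rho_h\to\rho$ in measure, and a.e. along a subsequence. Proposition 6 and Vitali's theorem give convergence in $L^\gamma((0,T)\times\Omega')$. In particular, $\overline p=p(\rho)$.

### Step 4: momentum and energy

Integrate (13) in time with $\psi\in C_c^\infty([0,T)\times\Omega)$, and integrate the first term by parts. We have $\tilde m_h\rightharpoonup\rho u$ and $m_h\otimes u\rightharpoonup\rho u\otimes u$. On the support of $\psi$, $p_h^*\to p(\rho)$ in $L^1$. By (V4), the viscous term tends to $\int_0^TA(u,\psi)$. This proves (ii).

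Since $1/\gamma+2/s<1$, we have $\int|\rho_h-\rho||u|^2\to0$ for a.e. $t$, and this integral is at most $C\|u(t)\|_s^2$. Together with Lemma 4, this gives $\sqrt{\rho_h}\hat u_h\to\sqrt\rho u$ in $L^2(Q)$.

For $\psi\in C_c^\infty(Q)$,

$$\|u_h\|_h^2\ge2A_h(u_h,\Pi_h\psi)-A_h(\Pi_h\psi,\Pi_h\psi).$$

By (V2) and (V4), it follows that $\liminf_h\int_0^t\|u_h\|_h^2\ge\int_0^t(2A(u,\psi)-A(\psi,\psi))$. Let $\psi\to u$ in $L^2(0,T;H_0^1)$. Then (10) and Fatou's lemma, along a subsequence on which $\sqrt{\rho_h}\hat u_h$ converges a.e., give (iii). This completes the proof of Theorem 1. ∎

## 8. The three schemes satisfy (V1)–(V4)

In each example, $\Pi_h$ is built from local means over pieces of hyperplanes and reproduces constants locally. So (V2) follows from the scaled trace and Poincaré inequalities.

### Karper's method [K, FKP]

The mesh is simplicial. The space $\mathcal V_h$ is the Crouzeix–Raviart space: piecewise affine fields whose face means are continuous and vanish on the boundary. The field $\hat v$ consists of the cell means, and $v_\sigma$ is the face mean of $v\cdot n_\sigma$. The form $A_h$ is $A$ with derivatives taken cell by cell. The interpolation $\Pi_h$ preserves face means.

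A face mean and the cell mean differ by at most $Ch|\nabla v|$, which gives (V1). On each cell, $\nabla\Pi_h\psi$ is the mean of $\nabla\psi$, which gives (V3) with $K^*=K$.

For (V4), put $\mathbb S=\mu\nabla\psi+(\mu+\lambda)(\operatorname{div}\psi)I$. Then

$$A_h(v,\Pi_h\psi)=\sum_K\int_K\nabla v:\mathbb S=-\int v\cdot\mathcal L\psi-\sum_\sigma\int_\sigma[v]\cdot\mathbb Sn_\sigma .$$

Each jump $[v]$ has zero mean, so we may subtract the face mean of $\mathbb S$. The trace inequality then bounds the last sum by $Ch\|v\|_h\|\nabla^2\psi\|_2$. Finally, $\|v-\hat v\|_2\le Ch\|v\|_h$.

### The MAC and collocated schemes

Both use a Cartesian mesh, here with no-slip boundary conditions.

* **MAC [HS, MS].** The nodes of the component $v^i$ are the centres of the interior faces normal to the $i$-th axis, and these values are the $v_\sigma$. On a cell, $\hat v^i$ is the average of the two face values. The value $(\Pi_h\psi)^i$ is the face mean of $\psi^i$.
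* **Collocated [FLMS].** The nodes are the cell centres, $\hat v=v$, and $v_\sigma=\{v\}\cdot n_\sigma$ on interior faces. The value $(\Pi_h\psi)^i$ is the mean of $\psi^i$ over the $(d-1)$-dimensional cube of side $2h$ centred at the node and normal to the $i$-th axis.

In both cases, extend the nodal values by zero. With $D_j^+$ the forward difference quotient, set

$$A_h(u,v)=\mu h^d\sum_{i,j}\sum_xD_j^+u^i(x)\,D_j^+v^i(x)+(\mu+\lambda)\int\operatorname{div}_hu\operatorname{div}_hv .$$

Differences at the boundary may carry any weights in $[1/C,C]$, which covers the usual ghost-cell conventions.

Each $e_\sigma(v)$ is bounded by a fixed number of neighbouring nodal differences, so (V1) holds. The divergence theorem gives (V3), with $K^*=K$ for MAC and with the doubled cube for the collocated scheme.

For (V4), surround each node of $v^i$ by the cube of side $h$ centred there. Let $\check v^i$ be the corresponding piecewise constant function, so that $\|\check v-\hat v\|_2\le Ch\|v\|_h$. In $A_h(v,\Pi_h\psi)$ make two replacements:

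* replace $D_j^+(\Pi_h\psi)^i$ by the mean of $\partial_j\psi^i$ over the common face of the two node cubes;
* replace $\operatorname{div}_h\Pi_h\psi$ by $\operatorname{div}\psi$.

Both replacements are exact for affine $\psi$. By the Bramble–Hilbert lemma, they cost at most $Ch\|v\|_h\|\nabla^2\psi\|_2$. Summation by parts turns the result into

$$-\mu\int\check v\cdot\Delta\psi+(\mu+\lambda)\int\operatorname{div}_hv\operatorname{div}\psi .$$

Now (V4) follows from (7), whose proof used only (V1). Theorem 1 therefore applies to all three schemes.

## References

[BM] L. Boccardo, F. Murat, Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations, *Nonlinear Anal.* 19 (1992).

[CDM] S. Conti, G. Dolzmann, S. Müller, The div–curl lemma for sequences whose divergence and curl are compact in $W^{-1,1}$, *C. R. Math.* 349 (2011).

[DL] R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989).

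[F] E. Feireisl, On compactness of solutions to the compressible isentropic Navier–Stokes equations when the density is not square integrable, *Comment. Math. Univ. Carolin.* 42 (2001).

[FKP] E. Feireisl, T. Karper, M. Pokorný, *Mathematical Theory of Compressible Viscous Fluids: Analysis and Numerics*, Birkhäuser, 2016.

[FL] E. Feireisl, M. Lukáčová-Medviďová, Convergence of a mixed finite element–finite volume scheme for the isentropic Navier–Stokes system via dissipative measure-valued solutions, *Found. Comput. Math.* 18 (2018).

[FLMS] E. Feireisl, M. Lukáčová-Medviďová, H. Mizerová, B. She, Convergence of a finite volume scheme for the compressible Navier–Stokes system, *ESAIM: M2AN* 53 (2019).

[FLSY] E. Feireisl, M. Lukáčová-Medviďová, B. She, Y. Yuan, Convergence of a finite volume method to weak solutions for the compressible Navier–Stokes–Fourier system, arXiv:2603.20758.

[FNP] E. Feireisl, A. Novotný, H. Petzeltová, On the existence of globally defined weak solutions to the Navier–Stokes equations, *J. Math. Fluid Mech.* 3 (2001).

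[GHLM] T. Gallouët, R. Herbin, J.-C. Latché, D. Maltese, Convergence of the MAC scheme for the compressible stationary Navier–Stokes equations, *Math. Comp.* 87 (2018).

[HPZ] G. Hong, H. Peng, C. Zhu, Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier–Stokes system on tori for γ > 4/3, arXiv:2611.25843.

[HS] R. Hošek, B. She, Stability and consistency of a finite difference scheme for compressible viscous isentropic flow in multi-dimension, *J. Numer. Math.* 26 (2018).

[K] T. K. Karper, A convergent FEM-DG method for the compressible Navier–Stokes equations, *Numer. Math.* 125 (2013); arXiv:1206.4368.

[KN] Y.-S. Kwon, A. Novotný, Consistency, convergence and error estimates for a mixed finite element/finite volume scheme to compressible Navier–Stokes equations with general inflow/outflow boundary data, arXiv:2005.00799.

[L] P.-L. Lions, *Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models*, Oxford, 1998.

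[LZ] Y. Liu, P. Zhang, Compactness from fractional momentum bounds and weak solutions of the compressible Navier–Stokes equations, arXiv:2611.27830.

[MS] H. Mizerová, B. She, Convergence and error estimates for a finite difference scheme for the multi-dimensional compressible Navier–Stokes system, arXiv:2002.07524.

[PS] C. Perrin, K. Saleh, A convergent FV-FEM scheme for the stationary compressible Navier–Stokes equations, arXiv:1907.03610.

[S] K. Soga, A finite difference method for inhomogeneous incompressible Navier–Stokes equations, arXiv:2302.14018.
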